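\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\odd}{\mathrm{odd}}
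\newcommand{\even}{\mathrm{even}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}

\begin{document}

\title[Exact Archimedean Periods of Cohomological Vectors]{Archimedean Periods, Cohomological Test Vectors, and the Working Hypothesis of Prasanna and Venkatesh}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The evidence which Prasanna and Venkatesh draw from period integrals for their conjecture on motivic cohomology depends on a hypothesis at infinity: on a cohomological vector, the archimedean Ichino--Ikeda integral should be a rational multiple of the expression given by the unramified formula. We prove this in every rank for the three families concerned, $\GL_{n+1}\times\GL_n$ over $\R$ and over $\C$, and $\SO_{n+1}\times\SO_n$ over $\C$. In fact we find the exact value of the integral on the minimal $K$-type, allowing non-trivial coefficients and continuous parameters. Calculations of this kind in all ranks were available only for $\GL_{n+1}(\C)\times\GL_n(\C)$.

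Following an idea of Chen, Jiang, Lin and Tian, we realize the test vector as an invariant highest weight function and work on a closed orbit in a flag variety. The method applies to any real reductive pair $(G,H)$ in which $H$ is transversal to a $\theta$-stable Borel subgroup. For all such pairs, the local period of the modular symbol is a ratio of volumes of compact symmetric spaces, times an explicit positive rational number.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec-intro}

Let $(\mathbf G,\mathbf H)$ be the pair $(\PGL_{n+1}\times\PGL_n,\GL_n)$ over $\Q$ or over an imaginary quadratic field, or the pair $(\SO_{n+1}\times\SO_n,\SO_n)$ over an imaginary quadratic field. In these three cases, the dimension of the locally symmetric space $Y_{\mathbf H}$ equals the lowest degree in which a tempered cuspidal representation of $\mathbf G$ has cohomology. Let $\varpi$ be a harmonic form of that degree which belongs to such a representation. The Ichino--Ikeda formula (\cite{II}; for general linear groups it comes from Rankin--Selberg theory) expresses
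\begin{equation}\label{eq-global}
\Big|\int_{Y_{\mathbf H}}\varpi\Big|^2\Big/\ip{\varpi,\varpi}
\end{equation}
as a central $L$-value, divided by an adjoint $L$-value, times normalized local integrals.

K. Prasanna and A. Venkatesh conjectured in \cite{PV} that a motivic cohomology group acts on the rational cohomology of an arithmetic group. As evidence they show that, under Beilinson's conjecture, \eqref{eq-global} has the value which their conjecture predicts, up to the square root of a rational number (\cite[Section 1.4]{PV}). To do so they impose {\sl working hypotheses} on the local integrals, chiefly in order to deal with the archimedean place, and they ask for a proof. There are two problems at that place.
\begin{enumerate}
\item {\bf Non-vanishing}: the local integral is non-zero on the cohomological vector.
\item {\bf Rationality}: on this vector, the local integral is a rational multiple of the product of $L$-factors which gives its value at an unramified place.
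\end{enumerate}
Problem (2) is the archimedean hypothesis; we give it a precise local form in Corollary \ref{cor-PV}. Without it, \eqref{eq-global} is known only up to a possibly transcendental constant.

For general linear groups, (1) is a theorem of B. Sun (\cite{Sun17}). The archimedean period relations of \cite{Jan19}, \cite{LLS} and \cite{JLS} compare the modular symbols at different twists or weights, but do not evaluate any of them. T. Ishii and T. Miyazaki (\cite{IM}), extending the spherical calculation of E. Stade (\cite{St}), computed Rankin--Selberg integrals on minimal $K$-types of principal series. This led to explicit modular symbols for $\GL_{n+1}(\C)\times\GL_n(\C)$ in \cite{HMN} and \cite{JT}. The Ichino--Ikeda integral of a spherical vector of $\GL_{n+1}\times\GL_n$ is treated in \cite{BLYZ}. Over $\R$, cohomological representations are not principal series, and we know of exact results only in low rank, such as \cite{HIM}. For complex orthogonal groups we know of no evaluation in general rank. A related problem, for certain discrete series of $\mathrm U(n-1,1)\times\mathrm U(n-2,1)$, was recently solved by F. Januszewski (\cite{Jan26}) by means of Gelfand--Tsetlin bases.

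We solve (1) and (2) for all three families and all $n$, by an exact formula. The new cases are the real case and the orthogonal case. We keep $\GL_{n+1}(\C)\times\GL_n(\C)$ in the statements because its calculation is needed for the real case.

\subsection{Tempered representations and minimal $K$-types}\label{sec-reps}
Fix $n\geq1$ and put $m=\lfloor n/2\rfloor$, $m'=n-m$. We distinguish the cases
$$
\text{(R)}\quad G_n=\GL_n(\R),\qquad \text{(C)}\quad G_n=\GL_n(\C),\qquad \text{(O)}\quad G_n=\SO_n(\C),
$$
where $\SO_n$ preserves the sum of squares. Embed $G_n$ in $G_{n+1}$ by $h\mapsto\diag(h,1)$. Let $G=G_{n+1}\times G_n$, let $H$ be the diagonal copy of $G_n$, let $K$ be the group of unitary elements of $G$, and let $U=K\cap H$.

A weight of type $\GL$ is a vector $\lambda=(\lambda_1,\dots,\lambda_{n+1};\lambda'_1,\dots,\lambda'_n)$, and a weight of type $\SO$ is a vector $\lambda=(\lambda_1,\dots,\lambda_{m'};\lambda'_1,\dots,\lambda'_m)$. These are the usual coordinates for $\GL_{n+1}\times\GL_n$ and $\SO_{n+1}\times\SO_n$, and we take the usual positive roots. Define sets of linear forms
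\begin{align*}
\Theta_{\GL}&=\{\lambda_i+\lambda'_j: i+j\leq n+1\}\cup\{-\lambda_i-\lambda'_j: i+j>n+1\},\\
\Theta_{\SO}&=\{\lambda_i+\lambda'_j\}\cup\{\lambda_i-\lambda'_j:i\leq j\}\cup\{\lambda'_j-\lambda_i:i>j\},
\end{align*}
and, for either type $*$, the function
\begin{equation}\label{eq-R}
R_*(\lambda)=\frac{\prod_{\vartheta\in\Theta_*}\Gamma(\frac12+\vartheta(\lambda))}{\prod_{\alpha>0}\Gamma(1+\ip{\lambda,\alpha^\vee})}.
\end{equation}
We call a dominant integral weight $\mu$ {\sl interlacing} if $\vartheta(\mu)\geq0$ for all $\vartheta\in\Theta_*$. By the classical branching laws (\cite[Section 8.1]{GW}), this holds exactly when the representation of highest weight $\mu$ has a non-zero vector fixed by the diagonal subgroup, and that vector is unique up to a scalar. If $\rho$ is the half sum of the positive roots, then $\vartheta(\rho)\in\frac12+\Z_{\geq0}$. Hence
\begin{equation}\label{eq-Rrational}
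R_*(\mu+\rho)\in\Q_{>0}\quad\text{for every interlacing }\mu.
\end{equation}

We consider the following irreducible tempered representations $\Pi=\Pi_{n+1}\otimes\Pi_n$ of $G$, and attach to each of them two weights $\lambda$ and $\mu$. Absolute values are the ordinary ones, also on $\C$.

In cases (C) and (O), $\Pi$ is any irreducible tempered representation. It is induced from a character $t\mapsto(t/\abs t)^\mu\abs t^\nu$ of a Borel subgroup, with $\mu$ dominant integral and $\nu$ purely imaginary. We put $\lambda=(\mu+\nu)/2$.

In case (R), let $D_k$ be the discrete series of $\GL_2(\R)$ with lowest weight $k+1$ on which the positive scalars act trivially. For $\ell=n,n+1$ and $r=\lfloor\ell/2\rfloor$, the representation $\Pi_\ell$ is induced from
$$
D_{k_1}\abs{\det}^{\nu_1}\otimes\cdots\otimes D_{k_r}\abs{\det}^{\nu_r}\ \big[\otimes\ \mathrm{sgn}^\epsilon\abs{\cdot}^{\nu_0}\big],\qquad k_1\geq\cdots\geq k_r\geq1,\quad \nu_j\in i\R,
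$$
where the bracket is present only for odd $\ell$. The corresponding blocks of $\lambda$ (of type $\GL$) and of $\mu$ (of type $\SO$) are
$$
\big(\tfrac{k_1}2+\nu_1,\dots,\tfrac{k_r}2+\nu_r,[\nu_0],-\tfrac{k_r}2+\nu_r,\dots,-\tfrac{k_1}2+\nu_1\big)\quad\text{and}\quad(k_1+1,\dots,k_r+1).
$$

These families contain all tempered cohomological representations (\cite[III.5]{BW}). In each case $\mu$ is the highest weight of the minimal $K$-type of $\Pi$, and this $K$-type has a $U$-fixed line if and only if $\mu$ is interlacing. (For the disconnected group in case (R), see Subsection \ref{sec-proof}.) We write $R_K$ and $\rho_K$ for $R_*$ and $\rho$ of the type of $K$, which is $\GL$ in case (C) and $\SO$ in cases (R) and (O). For a weight $\mu$ of type $\SO$, let $\abs\mu_\odd$ and $\abs\mu_\even$ be the sums of the coordinates which belong to the odd and to the even orthogonal factor.

\subsection{Local periods and their normalization}\label{sec-periods}
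Let $\omega$ be the invariant form of top degree on $H$ which has value $\pm1$ on the matrix units in cases (R) and (C). In case (O) it has value $\pm1$ on a basis made of Chevalley root vectors and a basis of the cocharacter lattice. Let $\abs\omega$ be the associated Haar measure, formed with Lebesgue measure on $\R$ and twice Lebesgue measure on $\C$. The local Ichino--Ikeda integral is
$$
\CP(v)=\int_H\ip{\Pi(h)v,v}\,\abs\omega(h).
$$
Put $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$ and $\Gamma_\C(s)=2(2\pi)^{-s}\Gamma(s)$. In case (R) let $\Delta_n=\prod_{j=1}^n\Gamma_\R(j)$. In the other cases let $\Delta_n=\prod_j\Gamma_\C(j)$, where $j$ runs over the degrees of $G_n$. These are $1,\dots,n$ for $\GL_n$, they are $2,4,\dots,2m$ for $\SO_{2m+1}$, and they are $2,4,\dots,2m-2,m$ for $\SO_{2m}$. Set
$$
\CL(\Pi)=\frac{\abs{L(\frac12,\Pi_{n+1}\times\Pi_n)}^2}{L(1,\Pi,\Ad)}\ \text{ in (R), (C)},\qquad
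\CL(\Pi)=\frac{L(\frac12,\Pi_{n+1}\times\Pi_n)}{L(1,\Pi,\Ad)}\ \text{ in (O)}.
$$
Here $\Ad$ is the adjoint representation on the whole dual Lie algebra. At an unramified finite place, the period of a spherical unit vector is the analogue of $\Delta_{n+1}\Delta_n^{-1}\CL(\Pi)$. The normalized period is therefore
$$
\CP^\natural(v)=\frac{\Delta_n}{\Delta_{n+1}}\cdot\frac{\CP(v)}{\CL(\Pi)}.
$$

\subsection{Cohomological test vectors and exact values}\label{sec-results}
Our starting point is the treatment of linear periods on $\GL_{2n}(\R)$ by C. Chen, D. Jiang, B. Lin and F. Tian (\cite{CJLT}). They replace the period by an integral over a closed orbit in a flag manifold. They then realize the test vector as a product of $(K\cap H)$-equivariant highest weight functions on $K$, each equal to $1$ at a base point which interlaces the coordinates. No basis of the minimal $K$-type is needed. We adapt this idea in three steps.
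\begin{enumerate}
\item The invariant highest weight function equals $1$ on a whole open orbit of the complexified subgroup. So its only effect on an integral over that orbit is to shift an exponent (Lemma \ref{lem-hw}).
\item A matrix coefficient of the minimal $K$-type is an integral of the squared modulus of this function over the closed $K_\C$-orbit in the flag variety of $G_\C$. After integration over $H$, the period becomes a quotient $J_G/J_K$ of two scalar integrals, one for $(G_\C,H_\C)$ and one for $(K_\C,U_\C)$ (Theorem \ref{thm-quotient}).
\item For interlaced flags, both integrals satisfy a recursion in $n$ which evaluates them (Theorem \ref{thm-J}). In case (R), the numerator is of type $\GL$ and the denominator is of type $\SO$.
\end{enumerate}

\begin{thm}[Main Theorem]\label{thm-main}
Let $\Pi$ be as in Subsection \ref{sec-reps}, with $\mu$ interlacing, and let $u$ be a $U$-fixed unit vector in its minimal $K$-type. Then $\CP(u)$ converges absolutely, and
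$$
\CP^\natural(u)=c(\mu)\,\frac{R_K(\rho_K)}{R_K(\mu+\rho_K)},\qquad
c(\mu)=\begin{cases}2^{\abs\mu_\even-\abs\mu_\odd}&\text{in case {\rm(R)}},\\ 1&\text{in cases {\rm(C), (O)}}.\end{cases}
$$
In particular, $\CP^\natural(u)$ is a positive rational number which does not depend on $\nu$.
\end{thm}

Write $\fg=\fk\oplus\fp$ and $\fh=\fu\oplus\fs$ for the Cartan decompositions, and put $d=\dim\fs$. Give $\fp$ the metric defined by positive rational multiples of the trace forms of the two factors, and let $\xi$ be a unit vector in $\wedge^d\fs\subset\wedge^d\fp$. Algebraic representations of the complexification $G_\C$ carry inner products invariant under its compact form $G_u\supset K$.

\begin{cor}[The archimedean hypothesis]\label{cor-PV}
In any of the three cases, let $F$ be an irreducible algebraic representation of $G_\C$ with an $H_\C$-fixed unit vector $w$. Let $\Pi$ be an irreducible tempered representation of $G$ with $\mathrm H^*(\fg,K^0;\Pi\otimes F^\vee)\neq0$. Let
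$$
\Omega\in\mathrm H^d(\fg,K^0;\Pi\otimes F^\vee)=\Hom_{K^0}(\wedge^d\fp_\C\otimes F,\Pi)
$$
be a generator of the cohomology of one irreducible $G^0$-summand of $\Pi$, and let $\norm\Omega$ be its Hilbert--Schmidt norm. Then
$$
\CP^\natural\big(\Omega(\xi\otimes w)\big)\big/\norm\Omega^2\in\Q_{>0}.
$$
\end{cor}

\begin{rk}
The situation of \cite{PV} is $F=\C$. Passing from $\GL$ to $\PGL$ removes the same factor from $\Delta_{n+1}/\Delta_n$ and from $L(1,\Pi,\Ad)$, and rescales $\xi$ by a number whose square is rational. A Tamagawa form for another rational structure on $H$ changes $\abs\omega$ by the square root of a rational number, which is the ambiguity allowed in \cite[(1.4.7)]{PV}. Our results are local. They do not concern the other assumptions of \cite{PV}, namely Beilinson's conjecture, the global period formula and the conditions at finite places.
\end{rk}

The first two steps of the proof work for general pairs. On a modular symbol the integrals $J_G$ and $J_K$ cancel, and we obtain the following formula.

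\begin{thm}\label{thm-volume}
Let $H\subset G$ be connected real reductive groups as in Subsection \ref{sec-setup}, and suppose that $\fg_\C=\fh_\C\oplus\fb$ for a Borel subgroup $B\subset G_\C$ stable under the Cartan involution $\theta$. Let $F$ be an irreducible algebraic representation of $G_\C$ with $\theta$-invariant highest weight $\eta$ and with an $H_\C$-fixed unit vector $w$. Let $\Pi=A_\fb(\eta)$, and let $\Omega$ span $\mathrm H^d(\fg,K;\Pi\otimes F^\vee)$. Then $v=\Omega(\xi\otimes w)$ satisfies
$$
\frac1{\norm\Omega^2}\int_{H/U}\ip{\Pi(h)v,v}\,dh=\frac{[H_\C\cap B:U_\C\cap B]}{\dim F}\cdot\frac{\vol(G_u/K)}{\vol(H_u/U)\,\vol(T_u/T)}.
$$
Here $G_u,H_u$ are the compact forms, $T_u=G_u\cap B$ and $T=K\cap B$. All norms, volumes and measures come from one invariant form on $\fg$.
\end{thm}

Several other ingredients have a history. The integral formula for matrix coefficients in step (2), and the passage between dual real forms, go back to M. Flensted-Jensen (\cite{FJ}). Sun extended the formula to cohomologically induced representations (\cite{Sun07}), and positivity of such coefficients underlies his non-vanishing theorem. We prove the version that we need, by an argument in the spirit of \cite{EV}. For open orbit integrals in this setting, see \cite{SV} and \cite{LLSS}. The identity behind step (3) is an archimedean variant of a $p$-adic identity of A. Murase and T. Sugano (\cite{MS}).

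Sections \ref{sec-orbit} and \ref{sec-J} deal with complex groups, Section \ref{sec-fund} with real groups, and Section \ref{sec-exact} contains the proofs of the three statements above.

\section{Open Orbits and Highest Weight Functions}\label{sec-orbit}

Let $\sH\subset\sG$ be connected complex reductive matrix groups, both stable under the conjugate transpose $g\mapsto g^*$. A subscript $u$ denotes the subgroup of unitary elements. Fix an invariant symmetric bilinear form $\beta$ on $\Lie\sG$ such that $\beta(X,Y^*)$ is a Hermitian inner product. All volumes refer to the real part of this product. Integrals over compact groups use probability measures. On a connected reductive $*$-stable subgroup $L$ we use the {\sl standard measure}, the product of the Riemannian measure of $L/L_u$ and the probability measure of $L_u$. The Riemannian measure of $L$ itself is $\vol(L_u)$ times the standard measure.

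Let $\sB$ be a Borel subgroup with Lie algebra $\fb=\fc\oplus\fn$, where $\fc=\fb\cap\fb^*$, and let $\rho$ be the half sum of the roots in $\fn$. Every $g\in\sG$ is uniquely $k\exp(Y)z$ with $k\in\sG_u$, $Y=Y^*\in\fc$ and $z\in\exp\fn$. For a linear form $\Lambda$ on $\fc$, put
$$
p_\Lambda(g)=e^{-2\Lambda(Y)}.
$$
Then $p_{\Lambda+\Lambda'}=p_\Lambda p_{\Lambda'}$ and $p_\Lambda(gb)=p_\Lambda(g)p_\Lambda(b)$ for $b\in\sB$. If $v_\eta$ is a unit highest weight vector of weight $\eta$ in an algebraic representation, then $p_\eta(g)=\norm{gv_\eta}^{-2}$.

A {\sl density} is a continuous function $f$ on $\sG$ with $f(gb)=f(g)p_{2\rho}(b)$ for $b\in\sB$. The map which sends $f$ to the measure $f(k)\,dk$ on $\sG/\sB=\sG_u/\sB_u$ is $\sG$-equivariant. In particular,
\begin{equation}\label{eq-density}
\int_{\sG_u}f(gk)\,dk=\int_{\sG_u}f(k)\,dk\qquad(g\in\sG).
\end{equation}

Assume from now on that $\sB$ is {\sl transversal} to $\sH$, that is, $\Lie\sG=\Lie\sH\oplus\fb$. Then $\sH\cap\sB$ is finite and $\sH\sB$ is Zariski open. Let $\delta>0$ be the squared modulus of the determinant, in orthonormal bases, of the orthogonal projection $\Lie\sH\to\fn^*$. Define
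$$
J(\Lambda)=\int_\sH p_\Lambda(h)\,dh.
$$

\begin{lemma}\label{lem-open}
For every density $f$ one has $\int_\sH f(h)\,dh=J(2\rho)\int_{\sG_u}f(k)\,dk$, and
$$
J(2\rho)=\frac{\abs{\sH\cap\sB}\,\vol(\sG_u/\sB_u)}{2^{\dim_\C\sH}\,\delta\,\vol(\sH_u)}.
$$
\end{lemma}

\begin{proof}
The map $\sH\to\sG/\sB$ is a covering of degree $\abs{\sH\cap\sB}$ of an open set of full measure. By equivariance, the pull-back of $f(k)\,dk$ is $Cf(h)\,dh$ with $C$ independent of $f$ and $h$. We compute $C$ at the identity. Give $\sG/\sB$ the $\sG_u$-invariant metric whose value at the base point is the given metric on $\fn^*$. The vector $Z\in\fn^*$ corresponds to $Z-Z^*\in\Lie\sG_u$, whose length is $\sqrt2$ times that of $Z$. Since $\dim\fn^*=\dim\sH$, the total volume is $2^{-\dim_\C\sH}\vol(\sG_u/\sB_u)$. The real Jacobian of the covering at the identity is $\delta$. Thus $C=2^{\dim_\C\sH}\delta\vol(\sH_u)/\vol(\sG_u/\sB_u)$. Both claims follow, the second by taking $f=p_{2\rho}$.
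\end{proof}

\begin{lemma}\label{lem-hw}
Let $V_\eta$ be an irreducible algebraic representation of $\sG$ with unit highest weight vector $v_\eta$ and an $\sH$-fixed unit vector $w$. Then $\ip{v_\eta,w}\neq0$, and
$$
\varphi_\eta(g)=\ip{gv_\eta,w}/\ip{v_\eta,w}
$$
is the unique holomorphic function with $\varphi_\eta(hb)=b^\eta$ for $h\in\sH$, $b\in\sB$. Moreover
\begin{equation}\label{eq-hwnorm}
\frac1{\dim V_\eta\,\abs{\ip{v_\eta,w}}^2}=\int_{\sG_u}\abs{\varphi_\eta(k)}^2dk=\frac{J(\eta+2\rho)}{J(2\rho)}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\ip{hbv_\eta,w}=b^\eta\ip{v_\eta,w}$. A non-zero matrix coefficient cannot vanish on the dense set $\sH\sB$, and this gives the first two assertions. The first equality in \eqref{eq-hwnorm} is Schur orthogonality. The second is Lemma \ref{lem-open} for the density $\abs{\varphi_\eta}^2p_{\eta+2\rho}$, which equals $\abs{\varphi_\eta}^2$ on $\sG_u$ and $p_{\eta+2\rho}$ on $\sH$.
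\end{proof}

By uniqueness, $\varphi_{\eta+\eta'}=\varphi_\eta\varphi_{\eta'}$. These functions play the part of the weight-building functions of \cite[Section 4]{CJLT}.

\section{The Orbit Integral for Linear and Orthogonal Groups}\label{sec-J}

In this section $\sG_n$ is $\GL_n(\C)$ or $\SO_n(\C)$, and we evaluate $J$ for $\sG=\sG_{n+1}\times\sG_n$ and $\sH=\sG_n$. The measure on $\sG_n$ is the standard one for $\beta(X,Y)=\tr(XY)$ in type $\GL$, and for $\beta(X,Y)=\frac12\tr(XY)$ in type $\SO$. Let $r_n$ be the rank of $\sG_n$ and $q_n$ its number of positive roots.

\subsection{Interlaced flags}\label{sec-flags}
Let $e_1,\dots,e_\ell$ be the standard basis of $\C^\ell$ and $r=\lfloor\ell/2\rfloor$. Put $f_j=(e_{\ell+1-2j}+ie_{\ell+2-2j})/\sqrt2$. Let $\sB_\ell$ consist of the elements of $\sG_\ell$ which are upper triangular in the orthonormal basis
\begin{equation}\label{eq-basis}
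f_1,\dots,f_r,[e_1],\bar f_r,\dots,\bar f_1,
\end{equation}
where $e_1$ is present for odd $\ell$. Deleting the first and last vectors leaves the basis for $\ell-2$. A Hermitian element $Y$ of the Cartan subalgebra is diagonal in this basis, and its first $r_\ell$ entries $y_j$ are orthonormal coordinates. Weights are written in the dual coordinates.

\begin{lemma}
The Borel subgroup $\sB=\sB_{n+1}\times\sB_n$ is transversal to $\sH$, and $\sH\cap\sB=\{1\}$.
\end{lemma}

\begin{proof}
Let $h\in\sB_n\cap\sB_{n+1}$. It fixes $e_{n+1}$ and preserves the line through $f=e_n+ie_{n+1}$, so it fixes $e_n$. It also preserves $(\C f+\C^{n-1})\cap\C^n=\C^{n-1}$. Hence $h\in\sB_{n-1}\cap\sB_n$, and $h=1$ by induction. Finally $\dim\sG_n=q_{n+1}+q_n$.
\end{proof}

Put $C_n(g)=\abs{\det g}^{-1}\det\big(\frac12(1+g^*g)\big)$ for $g\in\sG_n$. Define $\kappa_{n,s}=C_n^{-2s}$ in type $\GL$ and $\kappa_{n,s}=C_n^{-s}$ in type $\SO$. This function is invariant under inversion and under unitary translations on both sides, and
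$$
\kappa_{n,s}(\exp Y)=\prod_{j=1}^{r_n}(\cosh y_j)^{-2s}.
$$

\begin{lemma}\label{lem-gram}
Let $h\in\sG_n$. Write $h=kb$ in $\sG_{n+1}$, with $k$ unitary and $b\in\sB_{n+1}$ having positive diagonal entries in the basis \eqref{eq-basis}. Let $a,a'$ be the first and last of these entries, and let $b_0\in\sB_{n-1}$ be the middle block. Then
$$
C_n(hx^{-1})=\frac a{a'}\,C_{n-1}(b_0x^{-1})\qquad(x\in\sG_{n-1}).
$$
\end{lemma}

\begin{proof}
Let $f_1=(e_n+ie_{n+1})/\sqrt2$. In $\C^{n+1}\oplus\C^{n-1}$ consider the $n$ vectors
$$
\tfrac1{\sqrt2}(he_j,xe_j)\quad(1\leq j\leq n-1),\qquad(hf_1,0).
$$
Their Gram matrix is $\frac12(h^*h+\diag(x^*x,1))$, with determinant $\abs{\det h\det x}\,C_n(hx^{-1})$. The Gram matrix does not change if we replace $h$ by $b$. Now $bf_1=af_1$, $be_j\in b_0e_j+\C f_1$, and $f_1$ is orthogonal to $\C^{n-1}$. So the determinant also equals
$$
a^2\det\big(\tfrac12(b_0^*b_0+x^*x)\big)=a^2\abs{\det b_0\det x}\,C_{n-1}(b_0x^{-1}).
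$$
It remains to use $\abs{\det h}=aa'\abs{\det b_0}$.
\end{proof}

\subsection{A beta integral}
Put $\gamma(z)=2^{z-1}/\Gamma(z)$. Let $\sigma_n=\frac{n-1}2$ in type $\GL$ and $\sigma_n=\frac{n-2}2$ in type $\SO$. The next formula is of a classical kind; we include the proof because we need its constant. In it, $\lambda$ and $\rho$ are weights of $\sG_n$ alone.

\begin{prop}\label{prop-beta}
If $s$ is real and $\abs{\re\lambda_j}<s-\sigma_n$ for all $j$, then $I_n(s,\lambda)=\int_{\sG_n}\kappa_{n,s}(g)\,p_{\lambda+\rho}(g)\,dg$ converges absolutely, and
$$
I_n(s,\lambda)=\pi^{q_n}\prod_{j=1}^{r_n}\gamma_j(s)\,\Gamma(s-\sigma_n+\lambda_j)\,\Gamma(s-\sigma_n-\lambda_j).
$$
Here $\gamma_j(s)=\gamma(2s+1-j)$ in type $\GL$ and $\gamma_j(s)=\gamma(2s+2-2j)$ in type $\SO$.
\end{prop}

\begin{proof}
By H\"older's inequality and holomorphy, we may take $\lambda$ real and regular. We use two formulas of Harish-Chandra for complex groups (\cite[Chapters II and IV]{He}). Let $X$ run over the Hermitian part of $\Lie\sG_n$, to which $\lambda$ is extended by orthogonal projection. Let $\jmath(X)$ be the invariant function with $\jmath(Y)=\prod_{\alpha>0}\sinh\alpha(Y)/\alpha(Y)$, so that $\jmath^2$ is the Jacobian of the exponential map of the symmetric space. The first formula is
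$$
\int p_{\lambda+\rho}(\exp(X)k)\,dk=\jmath(X)^{-1}\int e^{-2\lambda(\Ad(k)X)}dk.
$$
The second says that, for a function $f$ invariant under unitary conjugation,
$$
\int f(X)e^{\zeta(X)}dX=\frac{(2\pi)^{q_n}}{\prod_{\alpha>0}\ip{\alpha,\zeta}}\int_{\R^{r_n}}f(Y)\prod_{\alpha>0}\alpha(Y)\,e^{\zeta(Y)}dY.
$$
(The constant can be read off from $f=e^{-\norm X^2/2}$.) Combining them and replacing $Y$ by $-Y$, we get
\begin{equation}\label{eq-flat}
I_n(s,\lambda)=\frac{\pi^{q_n}}{\prod_{\alpha>0}\ip{\alpha,\lambda}}\int_{\R^{r_n}}\prod_{\alpha>0}\sinh\alpha(Y)\prod_j\frac{e^{2\lambda_jy_j}}{(\cosh y_j)^{2s}}\,dY.
\end{equation}
The right side converges absolutely in the stated range. Euler's beta integral and an integration by parts give
\begin{align*}
\int_\R(\cosh y)^{-2t}e^{2xy}dy&=\gamma(2t)\,\Gamma(t+x)\Gamma(t-x),\\
\int_\R\sinh y\,(\cosh y)^{-2t}e^{2xy}dy&=x\,\gamma(2t)\,\Gamma(t-\tfrac12+x)\Gamma(t-\tfrac12-x).
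\end{align*}
Write $z=s-\sigma_n$. In type $\GL$ we have $\prod_\alpha\sinh\alpha(Y)=\det\big((\cosh y_j)^{i-1}e^{(n-i)y_j}\big)_{i,j}$. So the integral in \eqref{eq-flat} is
$$
\det\big(\gamma(2s+1-i)\,\Gamma(z+\lambda_j+n-i)\,\Gamma(z-\lambda_j)\big)_{i,j}.
$$
After removing the factors $\gamma$ and $\Gamma(z\pm\lambda_j)$, the entries are monic polynomials of degree $n-i$ in $\lambda_j$. Their determinant is $\prod_{i<j}(\lambda_i-\lambda_j)=\prod_\alpha\ip{\alpha,\lambda}$.

In type $\SO$ we have $\prod_\alpha\sinh\alpha(Y)=\det\big((\cosh y_j)^{2(m-i)}(\sinh y_j)^{n-2m}\big)_{i,j}$, and the integral is
$$
\det\big(\gamma(2s-2m+2i)\,\lambda_j^{n-2m}\,\Gamma(z+i-1+\lambda_j)\,\Gamma(z+i-1-\lambda_j)\big)_{i,j}.
$$
After removing the same factors, the entries are $\lambda_j^{n-2m}$ times monic polynomials of degree $i-1$ in $-\lambda_j^2$. Their determinant is $\prod_j\lambda_j^{n-2m}\prod_{i<j}(\lambda_i^2-\lambda_j^2)=\prod_\alpha\ip{\alpha,\lambda}$.
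\end{proof}

\subsection{The recursion}
We return to weights of $\sG_{n+1}\times\sG_n$, and put
$$
E_\GL(\lambda)=\prod_{i\leq m'}2^{\lambda_i-\lambda_{n+2-i}}\prod_{j\leq m}2^{\lambda'_j-\lambda'_{n+1-j}},\qquad E_\SO(\lambda)=4^{\abs\lambda_\odd}.
$$

\begin{thm}\label{thm-J}
Suppose that every argument of $\Gamma$ in \eqref{eq-R} has positive real part. Then the integral $J=J_*$ converges absolutely at $\lambda+\rho$, and
$$
J_*(\lambda+\rho)=\pi^{q_n}E_*(\lambda)R_*(\lambda).
$$
\end{thm}

\begin{proof}
We may take $\lambda$ real, so that all integrands are positive. Both sides equal $1$ for $n=0$ in type $\GL$ and for $n=1$ in type $\SO$. We argue by induction, and indicate $n$ by an index. Let $\Lambda=\lambda+\rho$. Let $\lambda''$ be the weight of $\sG_{n-1}$ obtained from the first block of $\lambda$ by deleting $\lambda_1$, and in type $\GL$ also $\lambda_{n+1}$. Define $\Lambda''$ likewise; it is $\lambda''$ plus the half sum for $\sG_{n-1}$. Denote by $p$, $p'$, $p''$ the functions on $\sG_{n+1}$, $\sG_n$, $\sG_{n-1}$ attached to the two blocks of $\Lambda$ and to $\Lambda''$. Put
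$$
(s,c)=\big(\tfrac12(\Lambda_1-\Lambda_{n+1}),\tfrac12(\Lambda_1+\Lambda_{n+1})\big)\ \text{ in type }\GL,\qquad(s,c)=(\Lambda_1,0)\ \text{ in type }\SO,
$$
and $\kappa_\ell=\kappa_{\ell,s}\abs{\det}^{-2c}$.

With the notation of Lemma \ref{lem-gram}, the quotient $p(h)/p''(b_0)$ is $a^{-2\Lambda_1}a'^{-2\Lambda_{n+1}}$ in type $\GL$. In type $\SO$ it is $a^{-2\Lambda_1}$, and $a'=a^{-1}$. In both types the lemma therefore says that
\begin{equation}\label{eq-kernel}
\kappa_n(hx^{-1})=\frac{p(h)}{p''(b_0)}\,\kappa_{n-1}(b_0x^{-1}).
\end{equation}
Since $\kappa_\ell$ is bi-invariant under the unitary subgroup, the Iwasawa decomposition gives
\begin{align*}
\int_{\sG_{n-1}}\kappa_{n-1}(b_0x^{-1})p''(x)\,dx&=I_{n-1}(s,\lambda''-c)\,p''(b_0),\\
\int_{\sG_n}\kappa_n(hx^{-1})p'(h)\,dh&=I_n(s,\lambda'+c)\,p'(x),
\end{align*}
where $c$ is added to or subtracted from every coordinate. Now integrate $\kappa_n(hx^{-1})p'(h)p''(x)$ over $\sG_n\times\sG_{n-1}$ in the two possible orders. By \eqref{eq-kernel},
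\begin{equation}\label{eq-recursion}
I_{n-1}(s,\lambda''-c)\,J_n(\Lambda)=I_n(s,\lambda'+c)\,J_{n-1}(\Lambda';\Lambda'').
\end{equation}
Our assumption implies that Proposition \ref{prop-beta} applies to both beta integrals, and that the induction hypothesis applies to $(\lambda';\lambda'')$. So $J_n/J_{n-1}$ is $\pi^{q_n-q_{n-1}}$ times
$$
\frac{2^{\lambda_1-\lambda_{n+1}}}{\Gamma(1+\lambda_1-\lambda_{n+1})}\cdot\frac{\prod_{j=1}^n\Gamma(\frac12+\lambda_1+\lambda'_j)\Gamma(\frac12-\lambda_{n+1}-\lambda'_j)}{\prod_{i=2}^n\Gamma(1+\lambda_1-\lambda_i)\Gamma(1+\lambda_i-\lambda_{n+1})}
$$
in type $\GL$, and $\pi^{q_n-q_{n-1}}$ times
$$
\Big[\frac{4^{\lambda_1}}{\Gamma(1+2\lambda_1)}\Big]\cdot\frac{\prod_{j=1}^m\Gamma(\frac12+\lambda_1+\lambda'_j)\Gamma(\frac12+\lambda_1-\lambda'_j)}{\prod_{i=2}^{m'}\Gamma(1+\lambda_1+\lambda_i)\Gamma(1+\lambda_1-\lambda_i)}
$$
in type $\SO$, where the bracket is present only for even $n$. These are exactly the factors of $E_*R_*$ which involve the deleted coordinates. The remaining factors form $E_*R_*$ at $(\lambda';\lambda'')$.
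\end{proof}

We record two further consequences of these last two displays. First, in each of them the linear forms in the numerator and in the denominator have the same sum. Hence $\sum_\vartheta\vartheta=\sum_{\alpha>0}\alpha^\vee$, and so
\begin{equation}\label{eq-GammaC}
\frac{\prod_{\vartheta}\Gamma_\C(\frac12+\vartheta(\lambda))}{\prod_{\alpha>0}\Gamma_\C(1+\ip{\lambda,\alpha^\vee})}=(2/\pi)^{\abs{\Theta_*}/2}\,\pi^{\dim\sG_n}R_*(\lambda).
\end{equation}
Here $\abs{\Theta_\GL}=n(n+1)$ and $\abs{\Theta_\SO}=2mm'$. Second, at $\lambda=\rho$ the quotient of gamma factors in the first display is $1/\Gamma(n+1)$. In the second it is $\Gamma(m)/\Gamma(2m)$ for $n=2m$, and $1/\Gamma(m+1)$ for $n=2m+1$. By induction,
\begin{equation}\label{eq-Rrho}
R_*(\rho)=\prod_j\Gamma(j)^{-1},\qquad j\text{ running over the degrees of }\sG_{n+1}.
\end{equation}

\section{Cohomological Vectors in the Fundamental Series}\label{sec-fund}

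We now pass to real groups, and reduce the period of a minimal $K$-type vector to the integrals of Section \ref{sec-orbit}. In this section the pair $(G,H)$ is general.

\subsection{Transversal real pairs}\label{sec-setup}
Let $H_\C\subset G_\C$, $\beta$ and a transversal Borel subgroup $B$ be as in Section \ref{sec-orbit}. Let $\theta$ be an algebraic involution of $G_\C$ which commutes with $*$ and preserves $H_\C$, $\beta$ and $B$. Let $G$ be the identity component of $\{g\in G_\C:\theta(g)=(g^*)^{-1}\}$, and define $H$ in the same way. Put $K=G\cap G_u$ and $U=H\cap G_u$, with complexifications $K_\C$ and $U_\C$. Write $\fg=\fk\oplus\fp$, $\fh=\fu\oplus\fs$ and $d=\dim\fs$.

The algebra $\fc$ is the complexification of a fundamental Cartan subalgebra $\ft\oplus\fa$ of $\fg$, and $B\cap K_\C$ is a Borel subgroup of $K_\C$; let $\rho_K$ be its half sum. The eigenspaces of $\theta$ in $\fg_\C=\fh_\C\oplus\fb$ give
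\begin{equation}\label{eq-split}
\fk_\C=\fu_\C\oplus(\fb\cap\fk_\C),\qquad\fp_\C=\fs_\C\oplus(\fb\cap\fp_\C).
\end{equation}
Thus $d=\dim(\fn\cap\fp_\C)$, and Section \ref{sec-orbit} applies both to $(G_\C,H_\C)$ and to $(K_\C,U_\C)$. We write $J_G,\delta_G$ and $J_K,\delta_K$ for the resulting objects. The restriction of $p_\Lambda$ to $K_\C$ is the function attached to $\Lambda|_\ft$.

Let $\Lambda$ be the differential of a unitary character of $\exp(\ft\oplus\fa)$. Assume that $\re\ip{\Lambda-\rho,\alpha}\geq0$ for the roots $\alpha$ in $\fn$, and that
$$
\mu=\Lambda|_\ft-2\rho_K
$$
is dominant for $K$. Let $M=\mathcal U(\fg_\C)\otimes_{\mathcal U(\fb^*)}\C_\Lambda$, with generator $m_0$. Apply to $M$ the derived Zuckerman functor in the middle degree $\dim(\fn\cap\fk_\C)$. By \cite[Theorems 5.80, 8.2 and 9.1]{KV}, the result is the Harish-Chandra module of an irreducible unitary representation $\Pi_\Lambda$. It contains the $K$-type $\tau$ of highest weight $\mu$ exactly once, and $\tau$ is the image of the bottom layer map, which is induced by the inclusion $\mathcal U(\fk_\C)m_0\subset M$. Let $v_\mu\in\tau$ be a unit highest weight vector.

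\subsection{Matrix coefficients as integrals over the closed orbit}
Define a holomorphic function $\varepsilon$ near $1\in G_\C$ by $\varepsilon(z\exp(Y)z')=e^{\Lambda(Y)}$, for $z\in\exp\fn$, $Y\in\fc$ and $z'\in\exp\fn^*$.

\begin{lemma}\label{lem-char}
Every $D\in\mathcal U(\fg_\C)^K$ acts on $\tau$ by the scalar $(D\varepsilon)(1)$.
\end{lemma}

\begin{proof}
The vector $m_0$ spans its $\ft$-weight space in $M$, so it is an eigenvector of $D$. By the Poincar\'e--Birkhoff--Witt theorem the eigenvalue is $(D\varepsilon)(1)$. Hence $D$ acts on $\mathcal U(\fk_\C)m_0$ by this scalar. The action of $D$ on $\Pi_\Lambda$ is obtained by applying the Zuckerman functor to the $\fk$-endomorphism $D$ of $M$ (\cite[Section 6.3]{Wa}). The claim follows from the naturality of the bottom layer map.
\end{proof}

\begin{prop}[compare \cite{FJ}, \cite{Sun07}]\label{prop-FJ}
For $v\in\tau$ and $X\in\fp$,
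$$
\ip{\Pi_\Lambda(\exp X)v,v}=\dim\tau\int_Kp_\Lambda\big(\exp(-X/2)k\big)\,\abs{\ip{kv_\mu,v}}^2\,dk.
$$
\end{prop}

\begin{proof}
Both sides are real analytic in $X$, so we may take $X$ small. Let $\Phi(g)\in\operatorname{End}(\tau)$ be the compression of $\Pi_\Lambda(g)$ to $\tau$. Near $g=1$ we have
\begin{equation}\label{eq-trace}
\tr\Phi(g)=\dim\tau\int_K\varepsilon(k^{-1}gk)\,dk.
\end{equation}
Indeed, both sides are analytic and invariant under conjugation by $K$, and by Lemma \ref{lem-char} their derivatives at $1$ along $\mathcal U(\fg_\C)^K$ agree. The function $\Phi$ and the identity \eqref{eq-trace} extend holomorphically to a neighbourhood of $1$ in $G_\C$. There $\Phi(y_1gy_2)=\tau(y_1)\Phi(g)\tau(y_2)$ for $y_1,y_2\in K_\C$ near $1$.

If $g=k\exp(Y)z$ is close to $G_u$, then $(g^*g)^{-1}=z^{-1}\exp(-2Y)(z^*)^{-1}$, whence $\varepsilon((g^*g)^{-1})=p_\Lambda(g)$. Take $y\in K_\C$ near $1$, put $A=\tau((yy^*)^{-1})$, and evaluate \eqref{eq-trace} at $y^{-1}\exp(X)(y^*)^{-1}$. We find
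$$
\tr\big(\Phi(\exp X)A\big)=\dim\tau\int_Kp_\Lambda\big(\exp(-X/2)yk\big)\,dk.
$$
Since $\Lambda|_\ft-\mu=2\rho_K$, the function $f(x)=p_\Lambda(\exp(-X/2)x)\,\norm{y^{-1}xv_\mu}^2$ is a density on $K_\C$. The last integrand is $f(yk)$. So \eqref{eq-density} gives
$$
\tr\big(\Phi(\exp X)A\big)=\dim\tau\int_Kp_\Lambda\big(\exp(-X/2)k\big)\,\ip{Akv_\mu,kv_\mu}\,dk.
$$
The operators $A$ include $\tau(\exp iZ)$ for all small $Z\in\fk$. By holomorphy and Burnside's theorem, they span $\operatorname{End}(\tau)$. The identity therefore holds for every $A$, and we take $A=\ip{\,\cdot\,,v}v$.
\end{proof}

\subsection{Integration over $H$}
For $X\in\fs$ let $\jmath_H(X)=\det(\sinh(\ad X)/\ad X)|_\fs$. The measure of $H/U$ in exponential coordinates is $\jmath_H(X)\,dX$.

\begin{lemma}[compare \cite{FJ}]\label{lem-mostow}
If $f$ is left $H_u$-invariant on $H_\C$, and is non-negative or integrable, then
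$$
\int_{H_\C}f(h)\,dh=2^{-d}\int_\fs\int_{U_\C}f\big(\exp(-X/2)y\big)\,\jmath_H(X)\,dy\,dX.
$$
\end{lemma}

\begin{proof}
The space $H_\C/H_u$ is simply connected and non-positively curved. Its submanifold $U_\C/U$ is closed and totally geodesic, with tangent space $i\fu$ and normal space $\fs$ at the base point. Hence the normal exponential map
$$
U_\C\times_U\fs\to H_\C/H_u,\qquad(y,X)\mapsto y\exp(X)H_u
$$
is a diffeomorphism. After translation by $\exp(-X)$, its differential at $(1,X)$ is $\cosh(\ad X)$ on $i\fu$ and $\sinh(\ad X)/\ad X$ on $\fs$. The operator $\ad X$ interchanges $\fu$ and $\fs$, so $(\ad X)^2$ has the same non-zero eigenvalues on both, with multiplicities. As $\cosh t\cdot\sinh(t)/t=\sinh(2t)/2t$, the Jacobian is $\jmath_H(2X)$. Apply this to $h\mapsto f(h^{-1})$, and replace $X$ by $X/2$ and $y$ by $y^{-1}$.
\end{proof}

\begin{thm}\label{thm-quotient}
Suppose that $\tau$ contains a $U$-fixed unit vector $u$, and that $J_G(\Lambda)$ converges absolutely. Then, with absolute convergence,
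$$
\int_H\ip{\Pi_\Lambda(h)u,u}\,dh=2^d\,\frac{J_G(\Lambda)}{J_K(\mu+2\rho_K)}.
$$
\end{thm}

\begin{proof}
Let $\varphi_\mu$ be the highest weight function of $(K_\C,U_\C)$. By Proposition \ref{prop-FJ} and \eqref{eq-hwnorm},
$$
\ip{\Pi_\Lambda(\exp X)u,u}=\frac{J_K(2\rho_K)}{J_K(\mu+2\rho_K)}\int_Kp_\Lambda\big(\exp(-X/2)k\big)\,\abs{\varphi_\mu(k)}^2dk.
$$
The integrand, as a function on $K_\C$, is a density, and $\varphi_\mu=1$ on $U_\C$. Lemma \ref{lem-open} thus gives
$$
\ip{\Pi_\Lambda(\exp X)u,u}=\frac1{J_K(\mu+2\rho_K)}\int_{U_\C}p_\Lambda\big(\exp(-X/2)y\big)\,dy.
$$
Integrate over $X\in\fs$ against $\jmath_H(X)\,dX$, and apply Lemma \ref{lem-mostow} to $\abs{p_\Lambda}$ and to $p_\Lambda$.
\end{proof}

\section{Exact Values of Archimedean Local Integrals}\label{sec-exact}

\subsection{Modular symbols}\label{sec-symbols}
We keep the general setting of Section \ref{sec-fund}.

\begin{proof}[Proof of Theorem \ref{thm-volume}]
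By definition $A_\fb(\eta)=\Pi_\Lambda$ with $\Lambda=\eta+2\rho$. Let $v_\fp$ be a unit vector in $\wedge^d(\fn\cap\fp_\C)$. Then $v_\fp\otimes v_\eta$ is a highest weight vector for $K$, of weight $\mu$. By \cite[Sections 3 and 5]{VZ}, the space
$$
\mathrm H^d(\fg,K;\Pi\otimes F^\vee)=\Hom_K(\wedge^d\fp_\C\otimes F,\Pi)
$$
has dimension one. We may therefore assume that $\Omega$ is the adjoint of the isometric embedding of $\tau$ which sends $v_\mu$ to $v_\fp\otimes v_\eta$. Then $\norm\Omega^2=\dim\tau$. The vector $v=\Omega(\xi\otimes w)$ is $U$-fixed, and
$$
\abs{\ip{v,v_\mu}}^2=\abs{\ip{\xi,v_\fp}}^2\,\abs{\ip{w,v_\eta}}^2.
$$
The projection $\fh_\C\to\fn^*$ is the orthogonal sum of the projections $\fu_\C\to\fn^*\cap\fk_\C$ and $\fs_\C\to\fn^*\cap\fp_\C$, and $\fs_\C$ is stable under $*$. Hence $\abs{\ip{\xi,v_\fp}}^2=\delta_G/\delta_K$. In particular $v\neq0$. Applying \eqref{eq-hwnorm} to $w$ and to $v/\norm v$, we obtain
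\begin{equation}\label{eq-vnorm}
\frac{\norm v^2}{\norm\Omega^2}=\frac1{\dim F}\cdot\frac{\delta_G}{\delta_K}\cdot\frac{J_G(2\rho)}{J_G(\eta+2\rho)}\cdot\frac{J_K(\mu+2\rho_K)}{J_K(2\rho_K)}.
\end{equation}
The integral $J_G(\Lambda)$ is finite by \eqref{eq-hwnorm}, so Theorem \ref{thm-quotient} applies to $v/\norm v$. It yields
$$
\frac1{\norm\Omega^2}\int_H\ip{\Pi(h)v,v}\,dh=\frac{2^d}{\dim F}\cdot\frac{\delta_G\,J_G(2\rho)}{\delta_K\,J_K(2\rho_K)}.
$$
Insert the values from Lemma \ref{lem-open}. The powers of $2$ cancel because $\dim H_\C-\dim U_\C=d$, and the theorem follows.
\end{proof}

Every pair $(\sG,\sH)$ of Section \ref{sec-orbit}, regarded as a pair of real groups, is covered: take $G_\C=\sG\times\sG$ and $B=\sB\times\sB$, with $\theta$ exchanging the factors. Another example is $\SO^0(n,1)\times\SO^0(n-1,1)\supset\SO^0(n-1,1)$, with the Borel subgroup of Subsection \ref{sec-flags} and with $\theta$ the conjugation by the reflection in $e_1$.

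\subsection{Measures and $L$-factors}
We return to the three cases of the Introduction. Let $dh$ be the standard measure on $H^0$, for the form $\tr(XY)$ in cases (R), (C) and $\frac12\tr(XY)$ in case (O).

\begin{lemma}\label{lem-constants}
The ratio $\abs\omega/dh$ on $H^0$ and the number $\CL(\Pi)$ are as follows.
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c}
&\abs\omega/dh&\CL(\Pi)\\\hline
\mathrm{(R)}&2^{n-1+n(n-1)/4}/\Delta_n&(2\pi)^{n(n+1)/2}R_\GL(\lambda)\\
\mathrm{(C)}&2^{n^2+n}/\Delta_n&2^{n^2+n}\pi^{n^2+n+1}\abs{R_\GL(\lambda)}^2\\
\mathrm{(O)}&2^{nm}/\Delta_n&2^{2mm'}\pi^{n^2-2mm'}\abs{R_\SO(\lambda)}^2
\end{array}
$$
In the last column $\mu$ is assumed to be interlacing.
\end{lemma}

\begin{proof}
The fibrations over spheres show that $\vol\SO_n(\R)=\prod_{j=2}^n2/\Gamma_\R(j)$ for the form $\frac12\tr$, and that $\vol\mathrm U(n)=\prod_{j=1}^n2/\Gamma_\C(j)$ for the form $\tr$. In case (R), $\abs\omega$ is the Riemannian measure, and the change from $\frac12\tr$ to $\tr$ multiplies $\vol\SO_n(\R)$ by $2^{n(n-1)/4}$. In case (C), $\abs\omega$ is $2^{n^2}$ times the Riemannian measure.

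In case (O), choose the Chevalley root vectors with $X_{-\alpha}=X_\alpha^*$. The basis is then orthonormal, except that for odd $n$ the $2m$ short root vectors have squared length $2$. So $\abs\omega$ is the Riemannian measure times $2^{n(n-1)/2}$, with a further factor $4^{-m}$ for odd $n$. From $\Gamma_\R(j)\Gamma_\R(j+1)=\Gamma_\C(j)$ and $\Gamma_\R(2j)=2^{j-1}\Gamma_\C(j)$ we get
\begin{equation}\label{eq-Deltas}
\Delta^{\mathrm{(R)}}_{2j+1}=\Delta^{\mathrm{(O)}}_{2j+1},\qquad\Delta^{\mathrm{(R)}}_{2j}=2^{j-1}\Delta^{\mathrm{(O)}}_{2j}.
\end{equation}
Thus $\vol\SO_n(\R)$ is $4^m/\Delta_n$ for odd $n$ and $2^m/\Delta_n$ for even $n$. This gives the first column.

Let $Q(\lambda)$ be the left side of \eqref{eq-GammaC}. Over $\C$, a weight $\vartheta$ of a representation of the dual group contributes $\Gamma_\C(s+\frac12\abs{\vartheta(\mu)}+\frac12\vartheta(\nu))$ to the $L$-factor. If $\vartheta(\mu)\geq0$ and $s$ is real, then $\pm\vartheta$ together contribute $\abs{\Gamma_\C(s+\vartheta(\lambda))}^2$. The weights in the numerator of $\CL(\Pi)$ are $\pm\Theta_*$. Hence $\CL(\Pi)=\abs{Q(\lambda)}^2\,\Gamma_\C(1)^{-\operatorname{rank}G}$, where the rank is $2n+1$ or $n$, and $\Gamma_\C(1)=1/\pi$.

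In case (R), the interlacing of $\mu$ means that the integers $k_j$ of the two factors interlace. It implies $\re\vartheta(\lambda)\geq0$ for all $\vartheta\in\Theta_\GL$. We have
\begin{gather*}
L(s,D_k\times D_l)=\Gamma_\C(s+\tfrac{k+l}2)\,\Gamma_\C(s+\tfrac{\abs{k-l}}2),\\
L(s,D_k\times\mathrm{sgn}^\epsilon)=\Gamma_\C(s+\tfrac k2),
\end{gather*}
and unramified twists translate $s$. Grouping the coordinates of $\lambda$ by blocks, we see that $\abs{L(\frac12,\Pi_{n+1}\times\Pi_n)}^2$ is the numerator of $Q(\lambda)$. In the same way $L(1,\Pi,\Ad)$ is the denominator of $Q(\lambda)$, times one factor $\Gamma_\C(1)$ for each of the $n$ blocks $D_k$, times $\Gamma_\R(1)=1$. So $\CL(\Pi)=\pi^nQ(\lambda)$. In all three cases, \eqref{eq-GammaC} now gives the second column.
\end{proof}

\subsection{Proof of the main results}\label{sec-proof}
Put $a_n=\lfloor(n+1)^2/4\rfloor$. This is the sum of the degrees of $\SO_{n+1}$. With $q_n$ of type $\SO$, it also equals $n+q_n$ and $n^2-2mm'-q_n$; moreover $q_{n+1}=mm'$. From \eqref{eq-Rrho} and \eqref{eq-Deltas} we obtain
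\begin{equation}\label{eq-DeltaR}
\Delta_{n+1}R_K(\rho_K)=\begin{cases}
2^{-m^2}\pi^{-a_n}&\text{in case (R)},\\
2^{-n(n+1)/2}\pi^{-(n+1)(n+2)/2}&\text{in case (C)},\\
2^{-mm'}\pi^{-a_n}&\text{in case (O)}.
\end{cases}
\end{equation}
We also have $E_\GL(\rho)=2^{n(n+1)/2}$ and $E_\SO(\rho)=2^{m^2}$.

\begin{proof}[Proof of Theorem \ref{thm-main}]
Since $\re\lambda$ is dominant and $\re\vartheta(\lambda)\geq0$ for all $\vartheta$, Theorem \ref{thm-J} applies to all the integrals below.

{\sl Cases} (C) {\sl and} (O). Let $\chi$ be the inducing character of the Borel subgroup $\sB$ of Subsection \ref{sec-flags}. Realize $\Pi$ by left translation on the functions with $f(gb)=\chi(b)^{-1}p_\rho(b)f(g)$, with the inner product of $L^2(K)$. The function
$$
f=\overline{\varphi_\mu}\cdot p_{\lambda+\rho}
$$
lies in this space. Its restriction to $K$ is a multiple of $k\mapsto\ip{w,kv_\mu}$, where $w\in V_\mu$ is $H$-fixed. So $f$ spans the $U$-fixed line of the minimal $K$-type. On $H$ we have $f=p_{\lambda+\rho}$ and $\abs f^2=p_{\mu+2\rho}$. By Lemma \ref{lem-open},
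$$
\ip{\Pi(h)f,f}=J(2\rho)^{-1}\int_Hp_{\lambda+\rho}(h^{-1}x)\,\overline{p_{\lambda+\rho}(x)}\,dx.
$$
Integrate over $h$, and use Theorem \ref{thm-J} together with $\abs{E_*(\lambda)}^2=E_*(\mu)$. This gives
$$
\int_H\ip{\Pi(h)u,u}\,dh=\frac{\abs{J_*(\lambda+\rho)}^2}{J_*(\mu+2\rho)}=\frac{\pi^{q_n}\abs{R_*(\lambda)}^2}{E_*(\rho)\,R_*(\mu+\rho)}.
$$
By Lemma \ref{lem-constants}, the number $\Delta_nR_*(\mu+\rho)\CP(u)/\CL(\Pi)$ equals
$$
2^{-n(n+1)/2}\pi^{n(n-1)/2-n^2-n-1}\ \text{ in (C)},\qquad2^{nm-m^2-2mm'}\pi^{q_n+2mm'-n^2}\ \text{ in (O)}.
$$
These are the values in \eqref{eq-DeltaR}, as required.

{\sl Case} (R). Apply Section \ref{sec-fund} to $(G^0,H^0)$. Here $\theta$ is the inverse transpose, and $\beta$ is half the sum of the two trace forms, so that it restricts to $\tr$ on $H_\C$. The flags of Subsection \ref{sec-flags} are self-dual for the sum of squares. Hence the Borel subgroup of type $\GL$ is $\theta$-stable, and its intersection with $K^0_\C=\SO_{n+1}(\C)\times\SO_n(\C)$ is the Borel subgroup of type $\SO$. Taking account of the two normalizations of $\beta$, we get
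$$
J_G=J_\GL,\qquad J_K=2^{n(n-1)/4}J_\SO,\qquad d=n(n+1)/2.
$$
Put $\Lambda=\lambda+\rho$. On the factor $\GL_\ell$, the $j$-th coordinate of $\Lambda|_\ft-2\rho_K$ is
$$
(k_j+\ell+1-2j)-(\ell-2j)=k_j+1,
$$
so the two meanings of $\mu$ agree. We use the standard comparison of parabolic and cohomological induction (\cite[Chapter XI]{KV}, \cite[Section 17]{Vo}). It says that the factor of $\Pi$ of odd rank stays irreducible on the identity component, that the factor of even rank splits in two, and that
$$
\Pi|_{G^0}=\Pi^+\oplus\Pi^-,\qquad\Pi^+\simeq\Pi_\Lambda.
$$
Any $h_0\in U\setminus U^0$ exchanges the two summands. The minimal $K$-type is $\tau\oplus\Pi(h_0)\tau$, so its $U$-fixed vectors correspond to the $U^0$-fixed vectors of $\tau$. Thus $u=(u^++\Pi(h_0)u^+)/\sqrt2$ for a $U^0$-fixed unit vector $u^+\in\tau$. The summands are orthogonal and $H=H^0\cup H^0h_0$, whence
$$
\CP(u)=2\int_{H^0}\ip{\Pi^+(h)u^+,u^+}\,\abs\omega(h)=\frac{2^{n+d}}{\Delta_n}\cdot\frac{J_\GL(\lambda+\rho)}{J_\SO(\mu+2\rho_K)}
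$$
by Theorem \ref{thm-quotient} and Lemma \ref{lem-constants}. The sum of all the $k_j$ is $\abs\mu_\even+\abs\mu_\odd-n$. So Theorem \ref{thm-J} and Lemma \ref{lem-constants} give
\begin{align*}
J_\GL(\lambda+\rho)&=2^{\abs\mu_\even+\abs\mu_\odd-n-d}\,\pi^{-n}\,\CL(\Pi),\\
J_\SO(\mu+2\rho_K)&=2^{2\abs\mu_\odd+m^2}\,\pi^{a_n-n}\,R_\SO(\mu+\rho_K).
\end{align*}
Therefore $\CP(u)=c(\mu)\,2^{-m^2}\pi^{-a_n}\CL(\Pi)\big/\big(\Delta_nR_\SO(\mu+\rho_K)\big)$, and \eqref{eq-DeltaR} finishes the proof.
\end{proof}

\begin{rk}
For $n=1$ in case (R) and $\nu=0$, the theorem says that $\CP(u)=2^{k+2}\Gamma(\frac{k+1}2)^2/\Gamma(k+1)$. This agrees with the Kirillov model of $D_k$, in which $u$ is proportional to $\abs x^{(k+1)/2}e^{-2\pi\abs x}$. For $\mu=0$ in cases (C) and (O), it says that the unramified formula holds exactly at a complex place.
\end{rk}

\begin{proof}[Proof of Corollary \ref{cor-PV}]
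By \cite[III.5]{BW} and \cite{VZ}, the highest weight $\eta$ of $F$ is $\theta$-invariant, and the $G^0$-summands of $\Pi$ have the form $A_\fb(\eta)$ with $\fb$ a $\theta$-stable Borel subalgebra. In our three cases all such $\fb$ are conjugate under $K$. In case (R) the element $h_0$ exchanges the two summands, preserves $\CP$ and fixes $\xi\otimes w$ up to sign. So we may assume that $\fb$ is the transversal Borel subalgebra used above; in the complex cases it is the one described at the end of Subsection \ref{sec-symbols}.

By the proof of Theorem \ref{thm-volume}, $v=\Omega(\xi\otimes w)$ is a non-zero $U^0$-fixed vector in the minimal $K$-type, so $\mu$ is interlacing. Consider the factors in \eqref{eq-vnorm}. The two quotients of values of $J$ are positive rational numbers, by Theorem \ref{thm-J} and \eqref{eq-Rrational}. (In the complex cases $J_G$ is a product of two integrals $J_*$.) The numbers $\delta_G$ and $\delta_K$ are rational, because the subspaces and the Hermitian form which define them are defined over $\Q(i)$. Hence $\norm v^2/\norm\Omega^2\in\Q_{>0}$.

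Finally, $\CP(v)$ depends only on the orthogonal projection of $v$ to the $U$-fixed vectors. It equals $\norm v^2\CP(u)$ in cases (C) and (O), and $\frac12\norm v^2\CP(u)$ in case (R). Theorem \ref{thm-main} completes the proof.
\end{proof}

\end{document}
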